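\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\def\BZ{\mathbb Z}
\def\BC{\mathbb C}
\def\SL{\mathrm{SL}}
\def\Sym{\mathrm{Sym}}
\def\Vol{\mathrm{Vol}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\calA{\mathcal A}
\def\calK{\mathcal K}
\def\calN{\mathcal N}
\def\calR{\mathcal R}
\def\calS{\mathcal S}
\def\calV{\mathcal V}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title[Torsion polynomials and the theta function of the cusp]{Torsion polynomials of hyperbolic knots and the theta function of the cusp}
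\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{torsion polynomials, hyperbolic knots, genus, cusp shape, theta functions, volume, symmetric powers.}

\begin{abstract}
The $n$-dimensional symmetric power of the holonomy of a hyperbolic knot defines a torsion polynomial whose degree bounds the genus from below. For large $n$ we locate all of its roots in an annulus $e^{-c_0n}\le |t|\le e^{c_0n}$. They are simple and exponentially close to a geometric progression whose ratio is the nome of the cusp. As a result, for every hyperbolic knot the degree grows linearly in $n$, the normalized polynomials of each parity converge on $\BC^\ast$ to a Jacobi theta function, and the polynomials grow at the rate given by the volume at every point other than the zeros of these theta functions.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}
\label{sec.intro}

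\subsection{Overview}

Let $K\subset S^3$ be a hyperbolic knot with complement $M$ and genus $g$. For $n\ge2$, twisting the Alexander polynomial by $\Sym^{n-1}$ of a lift of the holonomy gives the torsion polynomial $\tau_n(t)=\tau_{M,n}(t)$. Garoufalidis and Yoon~\cite{GY} study these polynomials through ideal triangulations, with the aim of understanding how the geometry of a knot is tied to its topology. We study them for large $n$, where a large part of their structure is dictated by the cusp. The following results hold for every hyperbolic knot.
\begin{itemize}
\item[(a)] We find all roots of $\tau_n$ in an exponentially wide annulus, up to an exponentially small error; see Theorem~\ref{thm.roots}.
\item[(b)] We prove that $\deg\tau_n$ grows linearly in $n$, with an explicit geometric lower bound for the slope; see Theorem~\ref{thm.degree}.
\item[(c)] We prove that the normalized polynomials of each parity converge on $\BC^\ast$ to a theta function of the cusp torus; see Theorem~\ref{thm.theta}.
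\item[(d)] We extend the volume formula for $\tau_n(t)$ from the unit circle to $\BC^\ast$ minus a discrete set; see Corollary~\ref{cor.volume}.
\end{itemize}

\subsection{The genus and the volume}

The degree of $\tau_n$, meaning its breadth as a Laurent polynomial, satisfies~\cite{FK}
\be
\label{eqn.genus}
\deg\tau_n\le n(2g-1)\,.
\ee
Dunfield, Friedl and Jackson~\cite{DFJ} conjectured that equality holds for $n=2$ and that $\tau_2$ is monic only for fibered knots. Equality holds for all $n$ if $K$ is fibered, and for $n=2$ if $K$ is libroid~\cite{AD}. Friedl and Vidussi~\cite{FV} showed that the analogous bound is sharp for some representation with finite image, but their representation is unrelated to the hyperbolic structure. See~\cite{KM} for recent work on monic characters. As far as we know, there was no linear lower bound on $\deg\tau_n$ for a general hyperbolic knot.

The size of $\tau_n$ is better understood. Building on M\"uller~\cite{Mu}, Menal-Ferrer--Porti~\cite{MP14} and Goda~\cite{Go}, B\'enard, Dubois, Heusener and Porti~\cite{BDHP} proved that
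\be
\label{eqn.vol}
\lim_{n\to\infty}\frac{\log|\Delta_n(t)|}{n^2}=\frac{\Vol(M)}{4\pi}\qquad\text{for } |t|=1\,,
\ee
where $\Delta_n=\tau_n$ for even $n$ and $\Delta_n=\tau_n/(t-1)$ for odd $n$. They also proved that $\Delta_n$ has no roots on the unit circle. Park~\cite{Pa} obtained a formula for the absolute value of the torsion at $t=1$, in which a theta constant and the eta function of the cusp appear. These results concern unitary values of $t$, whereas the degree counts roots, and the roots of $\Delta_n$ are not unitary. This leads to two problems.

\begin{problem}
\label{prob1}
Where are the roots of $\tau_n$, and what is their geometric meaning?
\end{problem}

\begin{problem}
\label{prob2}
Does $\deg\tau_n$ grow at the linear rate allowed by~\eqref{eqn.genus}?
\end{problem}

We solve the first problem in an exponentially wide annulus. For the second we obtain the correct order of growth. We do not prove that the slope equals $2g-1$, and our results say nothing about $n=2$ or about monicity.

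\subsection{Roots from the cusp}

Let $\omega$, with $\Im\omega>0$, be the cusp shape of $K$, that is, the ratio of the translations of the longitude and the meridian. Put
\be
\label{eqn.q}
q^x=e^{-2\pi i x/\omega},\qquad J_n=\BZ+\tfrac{n-1}2\,.
\ee
Then $q=q^1$ satisfies $|q|<1$. Our main theorem says that, for an explicit range of $c_0>0$ and all large $n$, the roots of $\tau_n$ in the annulus $e^{-c_0n}\le|t|\le e^{c_0n}$ are simple and are given by
\be
t_{n,j}=q^j\bigl(1+O(e^{-cn})\bigr),\qquad j\in J_n\,.
\ee
By~\eqref{eqn.genus} this pattern cannot persist beyond a radius $e^{Cn}$, so the width of the annulus has the optimal order.

The numbers $q^j$ arise as follows. A value of $t$, together with the signs of the lift, defines a flat line bundle on the cusp torus. The torus is an elliptic curve, and this bundle is holomorphically trivial exactly when $t=q^j$ for some $j\in J_n$. For large $n$, the Bochner formula of Matsushima and Murakami~\cite{MM} gives a spectral gap of size about $n/2$ away from the boundary, and the gap survives a non-unitary twist of size proportional to $n$. Near the boundary, the operator $\bar\partial$ of the elliptic curve contracts every Fourier mode except a holomorphic one. Each holomorphic mode creates exactly one root. The reduction to a complex of small eigenforms follows the method of Witten~\cite{Wi} and Helffer--Sj\"ostrand~\cite{HS}. We use neither analytic torsion nor a trace formula, except through~\eqref{eqn.vol} in Corollary~\ref{cor.volume}.

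\section{Torsion polynomials and twisted forms}
\label{sec.forms}

\subsection{The knot and its cusp}

Let $\phi:\pi_1(M)\to\BZ$ be the abelianization, and let $\mu,\lambda$ be a meridian and a longitude. Let $\rho:\pi_1(M)\to\SL_2(\BC)$ be the lift of the holonomy for which $\rho(\mu)$ has trace $2$. Then $\rho(\lambda)$ has trace $-2$~\cite{Ca}. The other lift replaces $t$ by $-t$ for even $n$. Fix an embedded closed horoball neighborhood of the cusp, and choose coordinates $(z,y)$ on the upper half-space so that it equals $(\BC/\Lambda)\times[1,\infty)$, where
\be
\rho(\mu)=\begin{pmatrix}1&z_\mu\\0&1\end{pmatrix},\qquad
\rho(\lambda)=-\begin{pmatrix}1&z_\lambda\\0&1\end{pmatrix},\qquad
\Lambda=\BZ z_\mu+\BZ z_\lambda\,.
\ee
Orient $\lambda$ so that $\omega=z_\lambda/z_\mu$ has positive imaginary part. Let $W$ be the compact manifold obtained by removing $\{y>1\}$ from $M$. Write $A$ for the area of $\partial W$ and $\ell=|z_\lambda|$ for the length of the longitude on it. Then
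\be
\label{eqn.logq}
\log|q|^{-1}=2\pi A/\ell^2\,.
\ee

\begin{definition}
A smooth closed real $1$-form $\theta$ on $W$ is \emph{admissible} if it represents $\phi$ and equals $p\,dz+\bar p\,d\bar z$ near $\partial W$ for a constant $p$. Let $L$ be the infimum of $\sup_W|\theta|$ over all admissible $\theta$.
\end{definition}

Admissible forms exist, and the norm of each of them on $\partial W$ is $2|p|=\ell/A$. Hence $\ell/A\le L<\infty$.

From now on we fix a number $c_0$ with $0<c_0<1/(2L)$ and an admissible $\theta$ with $c_0\sup|\theta|<1/2$. We also fix $r>0$ such that $\theta=p\,dz+\bar p\,d\bar z$ on an embedded collar $\{e^{-2r}\le y\le1\}$ of $\partial W$. The letters $c$ and $C$ denote positive constants that depend only on these choices and may change from line to line. All estimates are asserted for sufficiently large $n$, uniformly for $s$ in the rectangle
\be
\calR_n=\{s\in\BC\ :\ |\Re s|\le c_0n+2,\ |\Im s|\le\pi+2\}\,.
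\ee

\subsection{Roots and cohomology}

Let $V=\Sym^{n-1}\BC^2$, and let $\rho_n$ be the resulting representation of $\pi_1(M)$. The polynomial $\tau_n$ is the order of the $\BC[t^{\pm1}]$-module $H_1(M;V[t^{\pm1}])$. It is nonzero and is the inverse of the Reidemeister torsion~\cite[\S2]{BDHP}. By Poincar\'e duality, $t$ and $t^{-1}$ are roots of the same multiplicity~\cite{FKK}. The group $\rho(\ker\phi)$ is Zariski dense, being an infinite normal subgroup of a Zariski dense subgroup of $\SL_2(\BC)$. Therefore $H_0(M;V[t^{\pm1}])=0$.

Let $E\to W$ be the flat bundle of $\rho_n$. On $E$-valued forms put
\be
d_s=d+s\,\theta\wedge,\qquad s\in\BC\,.
\ee

\begin{lemma}
\label{lem.jump}
The number $e^s$ is a root of $\tau_n$ if and only if $d_s$ has nonzero first cohomology. It is a simple root if and only if the first cohomology of $d_{s+\epsilon}$, with coefficients in $\BC[\epsilon]/(\epsilon^2)$, has complex dimension one.
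\end{lemma}

\begin{proof}
By the de Rham theorem, $d_{s+\epsilon}$ computes cohomology with coefficients in $V\otimes R_k$, where $R_k=\BC[\epsilon]/(\epsilon^k)$ and $t$ acts by $e^{\pm(s+\epsilon)}$. The sign is a convention, and it does not matter because of the symmetry of the roots. Since $V$ is self-dual and $H_0$ vanishes, the universal coefficient theorem identifies the first cohomology with the space of $\BC[t^{\pm1}]$-linear maps from $H_1(M;V[t^{\pm1}])$ to $R_k$. Its dimension is $\sum_i\min(k,m_i)$, where the $m_i$ are the lengths of the cyclic summands of the corresponding primary component. Take $k=1$ and $k=2$.
\end{proof}

\subsection{A spectral gap}

An $\mathrm{SU}(2)$-invariant inner product on $V$ defines a Hermitian metric on $E$: at the point $\gamma\cdot(0,1)$ of hyperbolic space, $\gamma\in\SL_2(\BC)$, the norm of $v$ is $|\gamma^{-1}v|$. We write $\|\cdot\|$ for the $L^2$-norm and put
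\be
D_s=d_s+d_s^\ast\,.
\ee
Let $\calV$ be the space of $E$-valued forms of Sobolev class $H^1$ whose normal part vanishes on the boundary. We use the standard Hodge theory of the absolute boundary condition~\cite{Sc}. The space $\calV$ is the intersection of the domains of the maximal closed extension of $d_s$ and of its adjoint. On $\calV$ the operator $D_s$ is self-adjoint with discrete spectrum, it satisfies $\|D_s\eta\|^2=\|d_s\eta\|^2+\|d_s^\ast\eta\|^2$, and its kernel is the cohomology of $d_s$.

We also use the bundle $E$, the form $\theta$ and the operators $d_s$, $D_s$ on the model
\be
\calN=(\BC/\Lambda)\times(0,1]\,,
\ee
which shares the collar $\{e^{-2r}\le y\le 1\}$ with $W$. On $\calN$ we have $|\theta|=2|p|y\le\sup_W|\theta|$.

\begin{lemma}
\label{lem.gap}
If $\eta$ is a form of class $H^1$ on $W$ or on $\calN$ that vanishes on the boundary, then $\|D_s\eta\|\ge cn\|\eta\|$.
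\end{lemma}

\begin{proof}
By density we may assume that $\eta$ is smooth with compact support in the interior. Write $d=\nabla+T$, where $\nabla$ is the exterior derivative of the metric connection and $T=\sum_{i=1}^3 e^i\wedge S_i$. Here $(e^i)$ is an orthonormal coframe, and the $S_i$ are the Hermitian operators by which the halves of the Pauli matrices act on $V$. The formula of Matsushima and Murakami (\cite{MM}, see also~\cite{MP12}) reads
\[
\|D_0\eta\|^2=\|\nabla\eta\|^2+\|\nabla^\ast\eta\|^2+\langle(TT^\ast+T^\ast T)\eta,\eta\rangle\,.
\]
With $\iota_k$ the adjoint of $e^k\wedge$, we have
\[
TT^\ast+T^\ast T=\sum_iS_i^2+\sum_{i\ne k}e^i\wedge\iota_k\,[S_i,S_k]\,.
\]
The first sum is the scalar $(n^2-1)/4$, and each of the six commutators has norm $(n-1)/2$. Thus $\|D_0\eta\|\ge(n/2-4)\|\eta\|$ for $n\ge14$. The operator $D_s-D_0$ is Hermitian with square $|s|^2|\theta|^2$. The lemma follows from $c_0\sup|\theta|<1/2$.
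\end{proof}

The gap moves every question to the collar. Fix a smooth function $\chi$ of $y$, with values in $[0,1]$, that is supported in $\{y>e^{-2r}\}$ and equals $1$ on $\{y\ge e^{-r}\}$. Extend it by zero to $W$.

\begin{lemma}
\label{lem.local}
Let $\eta\in\calV$ and $0\le\beta\le1$. If $\|D_s(\chi\eta)\|\ge\beta\|\chi\eta\|$, then
\[
\|D_s\eta\|\ge(c\beta-C/n)\|\eta\|\,.
\]
\end{lemma}

\begin{proof}
For a real function $f$, the commutator $[D_s,f]$ has pointwise norm $|df|$. Choose a function $f$ that vanishes near $\partial W$ and equals $1$ on the support of $1-\chi$. Lemma~\ref{lem.gap} gives $\|f\eta\|\le(C/n)(\|D_s\eta\|+\|\eta\|)$. Hence
\[
\beta\|\eta\|\le\|D_s(\chi\eta)\|+\|(1-\chi)\eta\|\le\|D_s\eta\|+C\|f\eta\|\le C\|D_s\eta\|+(C/n)\|\eta\|\,.\qedhere
\]
\end{proof}

\section{The cusp}
\label{sec.cusp}

\subsection{Fourier modes and resonances}

Let $v_0,\dots,v_{n-1}$ be the orthonormal weight basis of $V$ in which the translation by $z$ acts as $e^{zN}$, with
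\be
Nv_k=\sqrt{k(n-k)}\;v_{k-1}\,.
\ee
We write an $E$-valued form on $\calN$ as $e^{zN}$ times a $V$-valued form. The latter is invariant under $z_\mu$, and it is multiplied by $(-1)^{n-1}$ under $z_\lambda$. In this trivialization the flat differential is $d+N\,dz\wedge$. The metric does not depend on $z$: the $v_k$ are orthogonal, and $|v_k|=y^{k-(n-1)/2}$.

Expand in the characters $e_\kappa=\exp(\kappa z-\bar\kappa\bar z)$, where $\kappa$ runs over the set $\calK$ defined by
\[
\kappa z_\mu-\bar\kappa\bar z_\mu\in2\pi i\,\BZ,\qquad
\kappa z_\lambda-\bar\kappa\bar z_\lambda\in2\pi i\,J_n\,.
\]
Distinct modes are orthogonal and are preserved by $d_s$ and $d_s^\ast$. Put $x=\log y$. On the mode $\kappa$ we have
\be
\label{eqn.mode}
d_s=(a+N)\,dz+b\,d\bar z+dx\,\partial_x,\qquad a=\kappa+sp,\quad b=-\bar\kappa+s\bar p\,.
\ee
The absence of $N$ from the coefficient of $d\bar z$ expresses the fact that $V$ is a holomorphic representation. We have $b=\bar p\,(s-s_\kappa)$ with $s_\kappa=\bar\kappa/\bar p$, and we call $s_\kappa$ a \emph{resonance}.

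\begin{lemma}
\label{lem.res}
The map $\kappa\mapsto s_\kappa$ is a bijection from $\calK$ onto the translated lattice
\[
\Sigma=2\pi i\,\BZ+(2\pi i/\omega)J_n\,,
\]
whose image under $\exp$ is $\{q^j:j\in J_n\}$. At $s=s_\kappa\in\calR_n$, the mode $\kappa$ satisfies $|a|\le(1/2-c)n$.
\end{lemma}

\begin{proof}
The periods of $a\,dz+b\,d\bar z=s\theta+\kappa\,dz-\bar\kappa\,d\bar z$ along $z_\mu$ and $z_\lambda$ are $s+2\pi il$ and $2\pi ij$. Here $(l,j)$ runs once through $\BZ\times J_n$ as $\kappa$ runs through $\calK$. The form is a multiple of $dz$ exactly when $2\pi ij=\omega(s+2\pi il)$. This proves the first claim. If $b=0$, then $\Re(a\,dz)=(\Re s)\theta$. Taking norms at $y=1$ gives $|a|\le|\Re s|\sup|\theta|$.
\end{proof}

\subsection{Away from the resonances}

\begin{lemma}
\label{lem.dbar}
If $\eta\in\calV$ is supported in the collar and lies in the mode $\kappa$, then $\|D_s\eta\|\ge c\,|s-s_\kappa|\,\|\eta\|$.
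\end{lemma}

\begin{proof}
Let $\iota$ be the contraction with $\partial/\partial\bar z$. Its norm on the collar is bounded independently of $n$. By~\eqref{eqn.mode} we have $d_s\iota+\iota d_s=b$. The boundary condition on $\eta$ allows us to integrate by parts, so
\[
b\|\eta\|^2=\langle\iota\eta,d_s^\ast\eta\rangle+\langle\iota d_s\eta,\eta\rangle\,.
\]
The right side is at most $C\|\eta\|\,\|D_s\eta\|$ in absolute value.
\end{proof}

Summing over the modes of $\chi\eta$ and applying Lemma~\ref{lem.local}, we obtain the following.

\begin{proposition}
\label{prop.off}
There is a constant $c_1>0$ such that, for all $\eta\in\calV$ and $s\in\calR_n$,
\[
\|D_s\eta\|\ge\bigl(c_1\min(\operatorname{dist}(s,\Sigma),1)-C/n\bigr)\|\eta\|\,.
\]
\end{proposition}

\subsection{The resonant mode}

In this subsection $s=s_\kappa\in\calR_n$, and all forms are defined on $\calN$ and lie in the mode $\kappa$. Thus $b=0$, and $d_s$ and $d_s^\ast$ preserve the degree in $d\bar z$.

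We use rescaled coefficients. If $u_k(x)$ is the coefficient of $e_\kappa v_k(dz)^m(d\bar z)^{m'}(dx)^{m''}$, where $m,m',m''\in\{0,1\}$, we put
\be
\label{eqn.alpha}
G_k=y^{\alpha}u_k,\qquad\alpha=k+m+m'-\tfrac{n+1}2\,.
\ee
Since $|dz|=\sqrt2\,y$ and the volume element is proportional to $y^{-2}dx$, the norm of this component is $2^{(m+m')/2}A^{1/2}$ times the norm of $G_k$ in $L^2(-\infty,0]$. In these coordinates $(a+N)\,dz$ acts as $ay+N$, and $dx\,\partial_x$ acts as $\partial_x-\alpha$.

\begin{lemma}
\label{lem.zero}
If $\eta$ has class $H^1$ and $m=m''=0$, then $\|d_s\eta\|\ge c\sqrt n\,\|\eta\|$.
\end{lemma}

\begin{proof}
Put $B=ay+N$ and $w_k=k-n/2$, and write $\alpha_k=w_k+m'-1/2$. Up to a common factor, $\|\eta\|^2$ and $\|d_s\eta\|^2$ are the integrals over $(-\infty,0]$ of $|G|^2$ and $2|BG|^2+\sum_k|G_k'-\alpha_kG_k|^2$. We combine three inequalities.

First, $[B^\ast,B]=[N^\ast,N]$ is diagonal with entries $2w_k+1$, so
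\be
\label{eqn.i}
|BG|^2\ge\sum_k2w_k|G_k|^2\,.
\ee
Second, $|NG|^2=\sum_k(n^2/4-w_k^2)|G_k|^2$, while $|NG|\le|BG|+(1/2-c)n|G|$ by Lemma~\ref{lem.res}. Hence, for some $\varepsilon>0$ independent of $n$,
\be
\label{eqn.ii}
C|BG|^2\ge\sum_k(\varepsilon n^2-w_k^2)|G_k|^2\,.
\ee
Third, if $\alpha_k<0$, then
\be
\label{eqn.iii}
\int|G_k'-\alpha_kG_k|^2=\int\bigl(|G_k'|^2+\alpha_k^2|G_k|^2\bigr)-\alpha_k|G_k(0)|^2\ge\alpha_k^2\int|G_k|^2\,.
\ee
Add $n$ times the integral of~\eqref{eqn.i}, the integral of~\eqref{eqn.ii}, and $50/\varepsilon$ times~\eqref{eqn.iii} for each $k$ with $\alpha_k<0$. On the right, $\int|G_k|^2$ has the coefficient
\[
\varepsilon n^2-w_k^2+2nw_k+(50/\varepsilon)\min(\alpha_k,0)^2\,.
\]
Recall that $|w_k|\le n/2$. If $w_k\ge0$, the coefficient is at least $\varepsilon n^2$. If $w_k<0$, then $-w_k^2+2nw_k\ge-\frac52n|w_k|$. For $|w_k|\le\varepsilon n/5$ the coefficient is therefore at least $\varepsilon n^2/2$. For $|w_k|>\varepsilon n/5$ we have $\alpha_k\le w_k/2$, and the last term is at least $\frac52n|w_k|$. Thus all coefficients are at least $\varepsilon n^2/2$, and $Cn\|d_s\eta\|^2\ge n^2\|\eta\|^2$.
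\end{proof}

\begin{proposition}
\label{prop.model}
There is a $1$-form $\psi$ of norm one, satisfying the absolute boundary condition, with the following properties.
\begin{itemize}
\item[(a)] $D_s\psi=0$, and the norm of $\psi$ on $\{y\le e^{-r}\}$ is at most $Ce^{-cn}$.
\item[(b)] Let $\eta$ have class $H^1$ and satisfy the absolute boundary condition. If $\eta$ has degree $0$, or has odd degree and is orthogonal to $\psi$, then $\|D_s\eta\|\ge c\sqrt n\,\|\eta\|$.
\end{itemize}
\end{proposition}

\begin{proof}
Lemma~\ref{lem.zero} gives the estimate in (b) for $0$-forms and for multiples of $d\bar z$. A $3$-form that satisfies the boundary condition vanishes on the boundary, so Lemma~\ref{lem.gap} applies to it. It remains to study the complex $\calA^0\to\calA^1\to\calA^2$ of forms that do not involve $d\bar z$.

Consider $D_s:\calA^1\to\calA^0\oplus\calA^2$, a system of ordinary differential operators on $(-\infty,0]$. Its adjoint is $d_s$ on $\calA^0$ and $d_s^\ast$ on $\calA^2$, and the two images are orthogonal. The first operator is bounded below by $c\sqrt n$, by Lemma~\ref{lem.zero}. An element of $\calA^2$ is a multiple of $dz\wedge dx$, so it is closed, and the boundary condition makes it vanish at $x=0$. The second operator is therefore bounded below by $cn$, by Lemma~\ref{lem.gap}. It follows that $D_s:\calA^1\to\calA^0\oplus\calA^2$ is onto, and is bounded below by $c\sqrt n$ on the orthogonal complement of its kernel.

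We now compute its index. The parameter $a$ enters through multiplication by $ae^x$, which is a compact map from $H^1$ to $L^2$ on $(-\infty,0]$. So we may replace $a$ by $0$. The complex then splits orthogonally into the complexes generated by the pairs $(v_k,\,v_{k-1}dz)$ for $1\le k\le n-1$, the complex generated by $v_0$, and the complex generated by $v_{n-1}dz$. On each pair, the inverse of $N\,dz$ is a bounded contraction, so the operator is invertible there. Each of the last two complexes is the map $\partial_x-\alpha:H^1\to L^2$, with $\alpha=-(n+1)/2$ and $\alpha=(n-1)/2$ respectively. This map is invertible for $\alpha<0$. For $\alpha>0$ it is onto, with kernel spanned by $e^{\alpha x}$. Hence the index is $1$, and the kernel of the original operator is a line. Let $\psi$ be a unit vector in it. This proves (b).

The decay in (a) is an estimate of Agmon type. Let $f_0$ be a smooth function of $x$ with values in $[0,1]$ that vanishes near $x=0$ and equals $1$ for $x\le-r/2$. For a small constant $c'>0$ put $f=f_0\exp(c'n\min(-x,r))$. Then $|df|\le c'nf+Ce^{c'nr/2}$, and Lemma~\ref{lem.gap} gives
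\[
cn\|f\psi\|\le\|[D_s,f]\psi\|\le c'n\|f\psi\|+Ce^{c'nr/2}\,.
\]
For $c'\le c/2$ we get $\|f\psi\|\le Ce^{c'nr/2}$. Since $f=e^{c'nr}$ on $\{x\le-r\}$, this proves (a).
\end{proof}

\section{Roots, degrees and theta functions}
\label{sec.roots}

\subsection{The small eigenvalues}

We return to the compact manifold $W$.

\begin{proposition}
\label{prop.small}
There is a constant $c_2>0$ with the following property. If $s=s_\kappa\in\calR_n$, then the eigenforms of $D_s^2$ with eigenvalue below $c_2$ span a two-dimensional space $\calS$. It has an orthonormal basis consisting of a $1$-form $\psi_1$ and a $2$-form $\psi_2$, and
\[
d_s\psi_1=\sigma\psi_2,\qquad d_s^\ast\psi_1=0,\qquad|\sigma|\le Ce^{-cn}\,.
\]
\end{proposition}

\begin{proof}
Let $\eta\in\calV$ either have degree $0$, or have odd degree and satisfy the single linear condition $\langle\chi\eta,\psi\rangle=0$. Apply Proposition~\ref{prop.model} to the mode $\kappa$ of $\chi\eta$, and Lemma~\ref{lem.dbar} to the other modes. Distinct resonances are a definite distance apart, so $\|D_s(\chi\eta)\|\ge c\|\chi\eta\|$. By Lemma~\ref{lem.local}, $\|D_s\eta\|^2\ge c_2\|\eta\|^2$ for some $c_2>0$.

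By the min-max principle, $D_s^2$ has no eigenvalue below $c_2$ in degree $0$, and at most one in odd degrees. On the other hand $\chi\psi\in\calV$ is a $1$-form with $\|\chi\psi\|\ge1/2$ and $\|D_s(\chi\psi)\|\le Ce^{-cn}$. So there is exactly one such eigenvalue in odd degrees. It occurs in degree $1$ and is at most $Ce^{-cn}$.

The nonzero eigenvalues in even and in odd degrees agree. The kernels have equal dimensions because $W$ has Euler characteristic zero. Hence there is exactly one eigenvalue below $c_2$ in even degrees, and it occurs in degree $2$. Finally, $d_s$ and $d_s^\ast$ preserve $\calS$, and $|\sigma|^2$ is the eigenvalue of $\psi_1$.
\end{proof}

\subsection{The roots}

\begin{theorem}
\label{thm.roots}
Let $K$ be a hyperbolic knot and let $0<c_0<1/(2L)$. There is a constant $c>0$ such that the following holds for all sufficiently large $n$.
\begin{itemize}
\item[(a)] For every $j\in J_n$ with $\bigl|\log|q^j|\bigr|\le c_0n$, exactly one root $t_{n,j}$ of $\tau_n$, counted with multiplicity, satisfies $|t_{n,j}\,q^{-j}-1|\le e^{-cn}$.
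\item[(b)] Every root $t$ of $\tau_n$ with $\bigl|\log|t|\bigr|\le c_0n$ is simple and satisfies $|t\,q^{-j}-1|\le e^{-cn}$ for some $j\in J_n$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a resonance $s_\kappa$ with $|\Re s_\kappa|\le c_0n+1$ and $|\Im s_\kappa|\le\pi+1$. Write $s=s_\kappa+\zeta$, where $|\zeta|\le\delta_0$. Here $\delta_0\le1$ is a small constant, independent of $n$ and $\kappa$, and less than half the distance between distinct resonances. Let $\Theta$ denote exterior multiplication by $\theta$, so that $d_s=d_{s_\kappa}+\zeta\Theta$.

\emph{Step 1: reduction to one holomorphic function.} Let $P$ be the orthogonal projection onto $\calS$, and put $h=d_{s_\kappa}^\ast D_{s_\kappa}^{-2}(1-P)$. Then
\[
d_{s_\kappa}h+hd_{s_\kappa}=1-P,\qquad h^2=hP=Ph=0,\qquad\|h\|\le c_2^{-1/2}\,.
\]
For small $\delta_0$ the operator $I_\zeta=(1+\zeta h\Theta)^{-1}$ exists on $L^2$. It preserves the domain of $d$, because $h$ maps $L^2$ into this domain. By the homological perturbation lemma~\cite{Cr}, $I_\zeta$ is a chain homotopy equivalence from the complex $\BC\psi_1\to\BC\psi_2$ with differential
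\be
\label{eqn.F}
F(\zeta)=\sigma+\zeta\langle\Theta I_\zeta\psi_1,\psi_2\rangle=\sigma+\gamma\zeta+O(|\zeta|^2),\qquad\gamma=\langle\Theta\psi_1,\psi_2\rangle,
\ee
to the complex with differential $d_s$. The function $F$ is holomorphic, and the error term is uniform in $n$ and $\kappa$. The same formulas apply with $\zeta$ replaced by $\zeta+\epsilon$, where $\epsilon^2=0$. By Lemma~\ref{lem.jump}, $e^s$ is a root of $\tau_n$ exactly when $F(\zeta)=0$, and a simple zero of $F$ gives a simple root.

\emph{Step 2: $\gamma$ is bounded away from zero.} Let $\eta$ be the orthogonal projection of $I_\zeta\psi_1$ onto the complement of the image of $d_s$. Then $\eta\in\calV$, and
\[
d_s^\ast\eta=0,\qquad d_s\eta=F(\zeta)I_\zeta\psi_2\,.
\]
We have $\|I_\zeta\psi_i-\psi_i\|\le C|\zeta|$ for $i=1,2$. For a $0$-form $f$, Proposition~\ref{prop.small} gives $\|f\|\le C\|d_{s_\kappa}f\|$, and hence $\|f\|\le C\|d_sf\|$ if $\delta_0$ is small. Since $d_{s_\kappa}^\ast\psi_1=0$, it follows that
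\[
|\langle\psi_1,d_sf\rangle|=|\zeta|\,|\langle\psi_1,\Theta f\rangle|\le C|\zeta|\,\|d_sf\|\,.
\]
Thus $\|\eta-\psi_1\|\le C|\zeta|$. After decreasing $\delta_0$, we have $\|\eta\|\ge1/2$ and $\|D_s\eta\|\le2|F(\zeta)|$. Proposition~\ref{prop.off} now gives
\be
\label{eqn.Flow}
|F(\zeta)|\ge c_1|\zeta|/4-C/n\,.
\ee
Fix $\delta\le\delta_0$, independent of $n$ and $\kappa$, so small that the error term in~\eqref{eqn.F} is at most $c_1|\zeta|/16$ for $|\zeta|\le\delta$. Comparing~\eqref{eqn.F} and~\eqref{eqn.Flow} at $\zeta=\delta$, and using $|\sigma|\le Ce^{-cn}$, we get $|\gamma|\ge c_1/8$ for large $n$.

\emph{Step 3: counting.} By Rouch\'e's theorem, $F$ has exactly one zero in the disk $|\zeta|\le\delta$, counted with multiplicity. By~\eqref{eqn.F} this zero satisfies $|\zeta|\le16|\sigma|/c_1\le Ce^{-cn}$. If instead $s\in\calR_n$ has distance at least $\delta$ from $\Sigma$, then $D_s$ is injective for large $n$ by Proposition~\ref{prop.off}, so $e^s$ is not a root. Every $t$ with $\bigl|\log|t|\bigr|\le c_0n$ equals $e^s$ for some $s$ with $|\Re s|\le c_0n$ and $|\Im s|\le\pi$. Both claims now follow from Lemma~\ref{lem.res}, after decreasing $c$.
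\end{proof}

\subsection{The degree}

\begin{theorem}
\label{thm.degree}
For every hyperbolic knot,
\[
0<\frac{\ell^2}{2\pi AL}\le\liminf_{n\to\infty}\frac{\deg\tau_n}{n}\le\limsup_{n\to\infty}\frac{\deg\tau_n}{n}\le2g-1\,.
\]
\end{theorem}

\begin{proof}
Theorem~\ref{thm.roots}(a) provides $2c_0n/\log|q|^{-1}+O(1)$ distinct roots. Let $c_0$ tend to $1/(2L)$ and use~\eqref{eqn.logq}. The upper bound is~\eqref{eqn.genus}.
\end{proof}

\subsection{The theta function}

For odd $n$, the root $t_{n,0}$ equals $1$, because it is the only root near $1$ and the roots are symmetric under inversion. So for large $n$ of either parity, $\Delta_n$ has no root on the unit circle, and its roots come in pairs $\beta^{\pm1}$. We multiply $\Delta_n$ by a power of $t$ so that $\Delta_n(t)=\Delta_n(t^{-1})$. Define
\be
\vartheta^{(n)}(t)=\prod_{j\in J_n,\ j>0}(1-q^jt)(1-q^jt^{-1})\,.
\ee
This depends only on the parity of $n$. By the Jacobi triple product, for even $n$ it is a constant multiple of $\sum_{m\in\BZ}(-1)^mq^{m^2/2}t^m$. For odd $n$ it is a constant multiple of the odd theta function divided by $t^{1/2}-t^{-1/2}$.

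\begin{theorem}
\label{thm.theta}
For every hyperbolic knot there is a constant $c>0$ such that, uniformly for $t$ in any compact subset of $\BC^\ast$,
\[
\frac{\Delta_n(t)}{\Delta_n(1)}=\frac{\vartheta^{(n)}(t)}{\vartheta^{(n)}(1)}+O(e^{-cn})\,.
\]
\end{theorem}

\begin{proof}
Put $f(\beta)=(1-\beta t)(1-\beta t^{-1})/(1-\beta)^2$. The left side is the product of $f(\beta)$ over the roots $\beta$ of $\Delta_n$ in the open unit disk. The quotient on the right is the product of $f(q^j)$ over the positive $j\in J_n$. We have $f(0)=1$, and $f$ is Lipschitz on $|\beta|\le|q|^{1/4}$, uniformly in $t$.

By Theorem~\ref{thm.roots}, the factors with $|q^j|\ge e^{-c_0n}$ are matched with roots for which $|f(t_{n,j})-f(q^j)|\le C|q^j|e^{-cn}$. By~\eqref{eqn.genus} there are at most $n(2g-1)$ other roots in the disk, and each has modulus at most $2e^{-c_0n}$. The sum of the remaining $|q^j|$ is $O(e^{-c_0n})$. The estimate follows, with a smaller $c$.
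\end{proof}

\begin{corollary}
\label{cor.volume}
If $t\in\BC^\ast$ is not of the form $q^j$ with $j\in\frac12\BZ\setminus\{0\}$, then
\[
\lim_{n\to\infty}\frac{\log|\Delta_n(t)|}{n^2}=\frac{\Vol(M)}{4\pi}\,.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm.theta}, $\Delta_n(t)/\Delta_n(1)$ is bounded away from $0$ and $\infty$ for large $n$. Apply~\eqref{eqn.vol} at $t=1$.
\end{proof}

Let $\theta_2(\omega)=\sum_me^{\pi i(m+1/2)^2\omega}$, $\theta_3(\omega)=\sum_me^{\pi im^2\omega}$ and $\theta_4(\omega)=\sum_m(-1)^me^{\pi im^2\omega}$.

\begin{corollary}
\label{cor.modular}
As $n$ tends to infinity through even values, the root of $\tau_n$ of largest modulus in the unit disk converges to $e^{-\pi i/\omega}$, and
\[
\frac{\Delta_n(-1)}{\Delta_n(1)}\longrightarrow\frac{\theta_3(\omega)}{\theta_2(\omega)}\,.
\]
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thm.roots} for $j=1/2$. By Theorem~\ref{thm.theta} the quotient converges to $\theta_3(-1/\omega)/\theta_4(-1/\omega)$. This equals $\theta_3(\omega)/\theta_2(\omega)$ by Jacobi's transformation formulas.
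\end{proof}

The limit has modulus greater than $1$ when $\Im\omega\ge6/5$, since then $|\theta_2(\omega)|<0.8$ and $|\theta_3(\omega)|>0.9$. For these knots and large even $n$, this proves the analogue of the inequality $|\tau_2(-1)|>|\tau_2(1)|$, which was observed for nearly all of the knots tabulated in~\cite{DFJ}.

\subsection{Example: the $4_1$ knot}

The figure-eight knot has $\omega=2\sqrt{-3}$, so $q=e^{-\pi/\sqrt3}\approx0.163$. For even $n$ the roots outside the unit circle, ordered by modulus, converge to
\[
e^{\pi/(2\sqrt3)}\approx2.477,\qquad e^{3\pi/(2\sqrt3)}\approx15.19,\qquad\dots
\]
and $\Delta_n(-1)/\Delta_n(1)$ converges to $\theta_3(\omega)/\theta_2(\omega)\approx7.60$. For comparison, $\tau_2=t^2-4t+1$ has the root $2+\sqrt3$ and the quotient $3$. The knot is fibered, so the roots of $\tau_n$ are the eigenvalues of the monodromy on the first cohomology of the fiber with coefficients in $V$. The largest of these grows exponentially with $n$~\cite{BDHP}, while by Theorem~\ref{thm.roots} the weakest expansion stays bounded.

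\section{Further discussion}

The cusp is the only source of bounded roots. On a closed hyperbolic $3$-manifold with a nonzero class $\phi$, the proof of Lemma~\ref{lem.gap} applies to all forms. It shows that, for large $n$, $\tau_n$ has no roots with $\bigl|\log|t|\bigr|\le c_0n$, whenever $c_0\sup|\theta|<1/2$ for some closed form $\theta$ representing $\phi$.

Since $L\ge\ell/A$, the lower bound in Theorem~\ref{thm.degree} is at most $\ell/2\pi$. Once $\bigl|\log|t|\bigr|$ exceeds $n/(2L)$, the twist is large enough to close the spectral gap in the thick part of $M$, and our argument gives no information about the roots there. The question that remains is whether those roots are numerous enough to give
\[
\lim_{n\to\infty}\frac{\deg\tau_n}{n}=2g-1
\]
for every hyperbolic knot.

\end{document}
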